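\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\CC{\mathbb{C}}
\def\KK{\mathbb{K}}
\def\d{\mathrm{d}}
\def\p{\partial}
\def\z{\zeta}
\def\cA{\mathcal{A}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\la{\langle}
\def\ra{\rangle}
\def\Ric{\mathrm{Ric}}
\def\im{\operatorname{im}}

\begin{document}

\title[On the Ricci rank of K\"ahler manifolds]{On the Ricci rank of K\"ahler manifolds with nonnegative bisectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the splitting conjecture of Wu and Zheng: the universal cover of a complete K\"ahler manifold of dimension $n$, with nonnegative bisectional curvature and Ricci rank $r$, has a flat factor $\CC^{n-r}$.
\end{abstract}

\maketitle

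\section{Introduction}

A K\"ahler manifold $(M,g,J)$ has \emph{nonnegative bisectional curvature} if its curvature tensor satisfies
\begin{equation}\label{bk}
R(X,\bar X,Y,\bar Y)\ge 0
\end{equation}
for all vectors $X,Y$ of type $(1,0)$. The Ricci form $\rho$ is then semi-positive, and the largest value taken on $M$ by its complex rank is called the \emph{Ricci rank} of $M$. Throughout the paper manifolds are connected, metrics are $C^\infty$, and dimensions are complex.

A flat local factor forces the Ricci rank to be smaller than the dimension. H.\ Wu and F.\ Zheng conjectured that on a complete manifold nothing else does (see \cite{WZ1}, \cite{WZ2}, and \cite[Conjecture 1]{Y}). We prove this conjecture:

\begin{theorem}\label{main}
Let $M$ be a complete K\"ahler manifold of dimension $n$ with nonnegative bisectional curvature and Ricci rank $r$. Then the universal cover of $M$ is holomorphically isometric to $\CC^{n-r}\times M'$, where the Ricci tensor of $M'$ is positive definite at some point.
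\end{theorem}

For compact $M$ this goes back to Howard, Smyth and Wu \cite{HSW}. Wu and Zheng \cite{WZ1}, \cite{WZ2} proved it for real analytic metrics with $r\le2$. C.\ Yu \cite{Y} proved it for metrics of bounded curvature, by extending Cao's splitting theorem for the K\"ahler--Ricci flow \cite{C}. We know of no earlier proof which avoids both analyticity and curvature bounds, even for surfaces. The splitting theorems of Ni and Tam \cite{NT1} need neither assumption, but they start from functions of controlled growth rather than from the Ricci tensor. The uniformization theorem recently announced in \cite{O} concerns strictly positive bisectional curvature, where $r=n$.

Our starting point is the argument by which A.\ Moroianu and S.\ Moroianu \cite{MM} show that compact pluricanonical locally conformally K\"ahler manifolds are Vaisman. There, two commuting vector fields $\xi$ and $J\xi$ span a foliation by flat, totally geodesic complex curves, and $\nabla\xi$ is shown to vanish by a maximum principle which involves only the Laplacian of the leaves. The kernel $L$ of $\rho$ also has flat, totally geodesic complex leaves, and a maximum principle on such leaves requires no bound on the curvature of $M$. Applied directly, this idea shows that $L$ is holomorphic, as Wu and Zheng already knew. We recall this in Section 2.

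Two difficulties remain, and both are again resolved on complex curves. First, the covariant derivative of $L$ still has a nilpotent complex linear part. If this part is not zero, we build from it a second foliation, whose leaves develop onto algebraic varieties (Section 3). Along an algebraic curve in such a leaf, completeness and \eqref{bk} yield a family of rational functions without zeros, and the rigidity of such functions gives a contradiction (Section 4). Hence $L$ is parallel.

Second, $L$ is only defined on an open set, and without analyticity a local splitting need not extend. In Section 5 we deform $\rho$ by the heat equation. The potential of the deformation is subharmonic along the leaves of $L$, and we show that it is constant on them. This yields the global splitting. The final section illustrates the role of the hypotheses by two examples.

\section{Preliminaries on the Ricci kernel}

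Let $E:=\mathrm{T}^{1,0}M$, with Hermitian product $\la X,Y\ra:=g(X,\bar Y)$. When speaking of geodesics we identify $E$ with the real tangent bundle. With our conventions, holomorphic vector fields $X,Y,e,e'$ satisfy
\begin{equation}\label{conv}
\nabla_{\bar Y}\nabla_Xe=-R(X,\bar Y)e,\qquad
X\bar X\la e,e'\ra=\la\nabla_Xe,\nabla_Xe'\ra-R(X,\bar X,e,\bar e').
\end{equation}

In Sections 2--4, $M$ is complete, satisfies \eqref{bk}, and has Ricci rank $r$ with $0<r<n$. Let $U$ be the open set where $\rho$ has rank $r$, let $L\subset E|_U$ be its kernel, and put $Q:=E/L$. If $T\in L$, then by \eqref{bk} $T$ is a null vector of each semi-positive form $R(\cdot,\cdot,Y,\bar Y)$. By polarization,
\begin{equation}\label{null}
R(T,\cdot)=0,\qquad R(\cdot,\cdot)T=0.
\end{equation}
So $L$ is the nullity distribution of $R$, on the set where the nullity is minimal. It is classical that $L$ is then integrable, and that its leaves are flat, totally geodesic and \emph{complete} \cite{Ma}.

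For a local section $T$ of $L$ we define two operators on $Q$, tensorial in $T$:
\[C_TX:=\nabla_XT \bmod L,\qquad C'_TX:=\nabla_{\bar X}T\bmod L.\]
The first is linear and the second is anti-linear. Differentiating $R(X,\bar Y)T=0$ and using the second Bianchi identity, we get
\begin{equation}\label{sym}
R(X,\bar Y)C_TX'=R(X',\bar Y)C_TX.
\end{equation}

The next lemma is known from \cite{WZ1}, \cite{WZ2}. We include a proof by the leafwise maximum principle. A similar argument was used by Burns \cite{B} for Monge--Amp\`ere foliations.

\begin{lemma}\label{hol}
The subbundle $L$ is holomorphic, and every $C_T$ is nilpotent.
\end{lemma}

\begin{proof}
For $t\in\CC$ consider the map
\begin{equation}\label{psi}
\Psi_t(p):=\exp_p(tT_p).
\end{equation}
By \eqref{null}, Jacobi fields along geodesics tangent to $L$ are affine in a parallel frame. Up to parallel transport, $\d\Psi_t$ therefore induces the map $1+tC_T+tC'_T$ on $Q_p$. Since $\rho$ is closed and the homotopy $s\mapsto\Psi_{st}$ moves along its kernel, $\Psi_t^*\rho=\rho$.

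On complex-valued $1$-forms on $Q$, the inverse of $\rho$ defines the Hermitian form $|\alpha^{1,0}|^2-|\alpha^{0,1}|^2$, the norms being those given by $\rho$. This form is preserved by $\Psi_t^*$. Hence
\[|t|\,|\lambda\circ C'_T|<|\lambda\circ(1+tC_T)|\qquad\text{for all }0\ne\lambda\in Q_p^*,\ t\in\CC.\]
Thus $1+tC_T$ is always invertible, so $C_T$ is nilpotent. Moreover, for $X\in Q_p$ the function $|t(1+tC_T)^{-1}C'_TX|^2$ is bounded and subharmonic on $\CC$, and vanishes at $t=0$. It is therefore identically zero, whence $C'_T=0$.
\end{proof}

We will have to cross points where the rank of $\rho$ drops. Let $\Theta:=\rho^r$, let $\bar\nabla$ be the $(0,1)$-part of $\nabla$, and consider the continuous functions
\[\Phi_j:=|\bar\nabla^j\Theta|^2,\qquad j\ge0.\]
Denote by $U^*\subset M$ the open set where at least one $\Phi_j$ is positive. In holomorphic coordinates, this means that some anti-holomorphic derivative $\bar\p^\beta\Theta_{\mathbf i\bar{\mathbf j}}$ of some coefficient of $\Theta$ is not zero. Clearly $U$ is a dense subset of $U^*$.

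On $U$ we have locally $\Theta=f\alpha\wedge\bar\alpha$, where $\alpha$ is a decomposable holomorphic $r$-form with kernel $L$. Each of the smooth forms $\sum_{\mathbf i}\bar\p^\beta\Theta_{\mathbf i\bar{\mathbf j}}\,\d z^{\mathbf i}$ is thus a multiple of $\alpha$ on $U$. Near any point of $U^*$ one of them does not vanish, and it is decomposable by continuity. Its kernel extends $L$ smoothly to $U^*$. By continuity, the extension is holomorphic and totally geodesic, it satisfies \eqref{null} and \eqref{sym}, and the $C_T$ are nilpotent.

\section{A foliation with algebraic leaves}

In this section and the next one we assume that some $C_T$ is not zero, and work towards a contradiction. Fix a component of $U^*$ on which this happens, and let $Z$ be the total space of $L$ over it, with projection $\pi:Z\to M$. We pull back $E,L,Q$ and $\nabla$ to $Z$ without changing the notation.

Let $T$ be the tautological section of $L$ over $Z$, and $C:=C_T$. By \eqref{conv} and \eqref{null}, the bundle map $\nabla T:\mathrm{T}^{1,0}Z\to E$ is holomorphic. The pair $(\d\pi,\nabla T)$ gives a holomorphic identification
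\[\mathrm{T}^{1,0}Z=\{(X,Y)\in E\oplus E\ :\ Y\equiv CX \bmod L\}.\]
In particular $C$ is holomorphic. Let $k\ge2$ be the least integer with $C^k\equiv0$, let $r_j$ be the maximal rank of $C^j$ on $Z$, and put
\[\nu:=\prod_{j=1}^{k-1}|\Lambda^{r_j}C^j|^2,\qquad Z_0:=\{\nu>0\}.\]
On the dense open set $Z_0$ all powers of $C$ have constant rank, so we can define holomorphic subbundles
\[I:=\im\nabla T=\{X\ :\ X\bmod L\in\im C\},\qquad
\cN:=\{(X,0)\ :\ X\bmod L\in\im C^{k-1}\}\]
of $E$ and $\mathrm{T}^{1,0}Z_0$ respectively. Note that $\d\pi$ is injective on $\cN$, and $L\subsetneq\d\pi(\cN)\subset I\subsetneq E$.

If $\xi$ is a section of $\cN$ and $\xi'$ is any $(1,0)$ vector field, then $\nabla_\xi T=0$, so $\nabla_\xi\nabla_{\xi'}T=\nabla_{[\xi,\xi']}T$. Thus $I$ is parallel in the directions of $\cN$. Moreover, \eqref{sym} gives
\begin{equation}\label{flat}
R(V,\bar Y)I=0\qquad\text{for all }V\in\d\pi(\cN),\ Y\in E.
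\end{equation}

\begin{lemma}\label{alg}
The distribution $\cN$ is integrable. Near each point of $Z_0$ there are a holomorphic frame $e_1,\dots,e_m$ of $I$ and holomorphic functions $y_1,\dots,y_m$ such that
\begin{equation}\label{dev}
\nabla e_a=0,\qquad \d\pi=\sum_a\d y_a\,e_a\qquad\text{along }\cN.
\end{equation}
On each local leaf $N$, the map $y=(y_1,\dots,y_m)$ is an immersion, and its components generate a field of transcendence degree $\dim N$ over $\CC$.
\end{lemma}

\begin{proof}
Take holomorphic coordinates centered at a point of $Z_0$, and let $\cO$ be the ring of formal power series in these coordinates. For a smooth function $f$, let $\hat f\in\cO$ be its Taylor series with all terms containing conjugate variables discarded. The map $f\mapsto\hat f$ is a ring morphism which commutes with holomorphic derivatives. In this proof, holomorphic bundles stand for their $\cO$-modules of formal sections.

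Choose coordinate fields $\p_j$ and a K\"ahler potential $\phi$ on $M$, and identify $E$ with $\cO^n$ by $e\mapsto(\widehat{\la e,\p_j\ra})_j$. For $\xi$ of type $(1,0)$ we have
\[\xi\la e,\p_j\ra=\la\nabla_\xi e,\p_j\ra,\qquad \xi(\phi_{\bar j}\circ\pi)=\la\d\pi(\xi),\p_j\ra.\]
Hence there are $x,v\in\cO^n$, without constant terms, such that $\d x=\d\pi$ and $\d v=\nabla T$. We introduce a formal parameter $\tau$, on which $\d$ does not act, and set
\[F_0:=v+\tau x,\qquad\text{so that}\qquad \d F_0(X,Y)=Y+\tau X.\]
Since $C$ is nilpotent, $Q[[\tau]]/(C+\tau)\cong Q$. The image of $\d F_0$ over $\cO[[\tau]]$ is thus the kernel of the surjection
\[\varepsilon:\cO[[\tau]]^n\to Q,\qquad\varepsilon\Big(\sum_i\tau^iX_i\Big):=\sum_i(-C)^i(X_i\bmod L).\]

We now divide repeatedly by $\tau$, as in N\'eron's smoothening process \cite[Chapter 3]{BLR}. More precisely, we construct for $0\le j\le k-1$ vectors $F_j\in\cO[[\tau]]^n$ without constant term, and injective $n\times n$ matrices $B_j$ over $\cO[[\tau]]$, such that
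\begin{equation}\label{ind}
\d F_0=B_j\,\d F_j,\qquad \im B_j=\varepsilon^{-1}(\im C^j).
\end{equation}
We start with $B_0=1$. If \eqref{ind} holds, then $\varepsilon B_j$ identifies the cokernel of $\d F_j$ with $\im C^j$, on which $\tau$ acts as $-C$. The cokernel of $\d F_j|_{\tau=0}$ is therefore the free module $\im C^j/\im C^{j+1}$, and the formal constant rank theorem applies to $F_j|_{\tau=0}$. After reordering the components we can write $F_j=(F',F'')$, where $\d F'$ is surjective and $F''\equiv q(F')\bmod\tau$ for some formal map $q$. Define
\begin{equation}\label{dil}
F_{j+1}:=\Big(F',\ \frac{F''-q(F')}{\tau}-c\Big),\qquad
A_j:=\begin{pmatrix}1&0\\ q'(F')&\tau\end{pmatrix},\qquad B_{j+1}:=B_jA_j,
\end{equation}
where $c$ removes the constant term and $q'$ is the Jacobian matrix of $q$. Then $\d F_j=A_j\,\d F_{j+1}$. Since $\d F'$ is surjective, $\im A_j=\im\d F_j+\tau\cO[[\tau]]^n$. It follows that $\im B_{j+1}=\ker\varepsilon+\tau\im B_j$, which gives \eqref{ind} for $j+1$.

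By \eqref{ind}, a formal vector field $(X,Y)$ annihilates $F_j|_{\tau=0}$ if and only if $Y+\tau X\in\tau\im B_j$, that is, if and only if $Y=0$ and $X\bmod L\in\im C^j$. Consequently
\begin{equation}\label{ker}
\cN\subset\ker\d F_j|_{\tau=0}\quad\text{for }j\le k-1,\qquad\text{with equality for }j=k-1.
\end{equation}
The equality shows that $\cN$ is formally involutive at every point, hence integrable. By \eqref{conv} and \eqref{flat}, $\nabla$ defines a flat holomorphic partial connection on $I$ along $\cN$, and this provides the frame $e_a$. As $\nabla$ is torsion-free, the components of $\d\pi|_\cN$ in this frame are closed along the leaves. This provides the functions $y_a$, and $y$ is an immersion on the leaves because $\pi$ is.

Let us now restrict all series to the leaf $N$ through the base point. Denote by $\KK$ the fraction field of the ring of formal series on $N$, and by $\cP\subset\KK$ the $\CC$-algebra generated by the components of $x$. On $N$ the $e_a$ are identified with constant, linearly independent vectors, so by \eqref{dev} the $y_a$ also generate $\cP$.

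By \eqref{ker}, each $F_j|_{\tau=0}$ vanishes on $N$. Thus $F_0=\tau x$ on $N$, and \eqref{dil} shows inductively that
\[F_j|_N\in\tau\cP[[\tau]]^n,\qquad j\le k-1.\]
Let $\delta:\cP\to\KK$ be any $\CC$-derivation, acting coefficientwise on series in $\tau$. Since $F'|_N$ is divisible by $\tau$, each coefficient of $q(F')$ is a polynomial in those of $F'$. The chain rule therefore applies, and gives $\delta F_j=A_j\,\delta F_{j+1}$. Hence
\[\delta x=B_{k-1}\big(\tau^{-1}\delta F_{k-1}\big),\qquad \tau^{-1}\delta F_{k-1}\in\KK[[\tau]]^n.\]
Applying $\varepsilon$ and using \eqref{ind}, we find $\delta x\in\d\pi(\cN)\otimes\KK$. As $\delta$ is determined by $\delta x$, the $\KK$-vector space of these derivations has dimension at most $\dim N$. This dimension is the transcendence degree of $\cP$. The opposite inequality holds because $y$ is an immersion.
\end{proof}

We next describe the metric along curves in the leaves. Let $D\subset\CC$ be a small disc, and write the points of $D^n$ as $(b,\z)$, with $\z\in D$. A \emph{special chart} is a holomorphic map $w:D^n\to Z_0$, with values in an open set as in Lemma \ref{alg}, such that $\p w/\p\z\in\cN$ and $\pi\circ w$ is an open embedding. Every germ of immersed holomorphic curve tangent to $\cN$ is of the form $w(0,\cdot)$. Indeed, it suffices to translate the curve, in a foliation chart, in $n-1$ suitable constant directions.

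We use $(b,\z)$ as coordinates on $M$, with coordinate fields $\p_1,\dots,\p_n$, and we denote $\p/\p\z$ by a dot. By \eqref{dev},
\begin{equation}\label{V}
V:=\p_n=\sum_a\dot y_ae_a,\qquad\nabla_Ve_a=\nabla_{\bar V}e_a=0.
\end{equation}
In particular the matrix $G_{a\bar c}:=\la e_a,e_c\ra$ depends only on $b$. We put $\mu_{a\bar j}:=\la e_a,\p_j\ra$, and write $X^\perp$ for the component of $X$ orthogonal to $I$.

\begin{lemma}\label{line}
The following hold on each line $b=\mathrm{const}$ of a special chart.

{\rm(i)} The functions $g_{i\bar j}$, $\mu_{a\bar j}$ and all their partial derivatives, in all directions, are polynomials with constant coefficients in the $y_a$, their partial derivatives, and the conjugates of these. In particular they are real analytic in $\z$.

{\rm(ii)} Let $X$ be a constant linear combination of the $\p_i$, and $W_a:=(\nabla_Xe_a)^\perp$. For two points $\z,\z_0$ of the line, set $s_a:=y_a(\z)-y_a(\z_0)$ and $e:=\sum s_ae_a(\z_0)$. Then
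\begin{equation}\label{two}
|X^\perp(\z)|^2=\Big|X^\perp(\z_0)+\sum_as_aW_a(\z_0)\Big|^2-R_{\z_0}(X,\bar X,e,\bar e).
\end{equation}
\end{lemma}

\begin{proof}
(i) From \eqref{V} we get $V\mu_{a\bar j}=0$ and
\[\bar V\mu_{a\bar j}=\la e_a,\nabla_{\p_j}V\ra=\p_{\bar j}\la e_a,V\ra=\bar V\p_{\bar j}\sum_cG_{a\bar c}\bar y_c.\]
So $\mu_{a\bar j}=\p_{\bar j}\sum_cG_{a\bar c}\bar y_c+\beta_{a\bar j}$, where the $\beta_{a\bar j}$ are smooth functions of $b$. Define a Hermitian matrix $\kappa$ by
\[g_{i\bar j}=\p_i\p_{\bar j}\sum_{a,c}G_{a\bar c}y_a\bar y_c+\p_i\sum_ay_a\beta_{a\bar j}+\overline{\p_j\sum_ay_a\beta_{a\bar i}}+\kappa_{i\bar j}.\]
The first two terms add up to $\p_i\sum_ay_a\mu_{a\bar j}$, and the third is anti-holomorphic in $\z$. The K\"ahler condition gives $Vg_{i\bar j}=\p_ig_{n\bar j}=V\p_i\sum_ay_a\mu_{a\bar j}$, so $V\kappa=0$. Being Hermitian, $\kappa$ depends only on $b$. This proves (i).

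(ii) The projection onto $I^\perp$ is parallel along the line, and $[X,V]=0$. Hence
\begin{equation}\label{jac}
\nabla_{\bar V}X^\perp=0,\qquad\nabla_VX^\perp=\sum_a\dot y_aW_a,\qquad\nabla_VW_a=0.
\end{equation}
By \eqref{flat}, $R(V,\bar V,X^\perp,\overline{X^\perp})=R(X,\bar X,V,\bar V)$. Using \eqref{conv} along the line we obtain
\[V\bar V|X^\perp|^2=\sum_{a,c}\theta_{a\bar c}\,\dot y_a\overline{\dot y_c},\qquad
\theta_{a\bar c}:=\la W_a,W_c\ra-R(X,\bar X,e_a,\bar e_c).\]
Again by \eqref{conv}, $\theta=X\bar XG-(XG)G^{-1}(\bar XG)$, which is constant on the line. The two sides of \eqref{two} therefore differ by a real harmonic function of $\z$. By \eqref{jac}, this function and all its holomorphic derivatives vanish at $\z_0$, so it is zero.
\end{proof}

\section{The Ricci kernel is parallel}

\begin{proposition}\label{par}
The subbundle $L$ is parallel on $U$.
\end{proposition}

\begin{proof}
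By Lemma \ref{hol} we only have to exclude the situation of Section 3.

\smallskip
\emph{Step 1: choice of an algebraic curve.} Work near a point of $Z_0\cap\pi^{-1}(U)$. After renumbering, $y_1,\dots,y_d$ are coordinates on the leaves and $\d\pi(\p/\p y_1)\notin L$. We complete them to a foliation chart by first integrals of $\cN$, and take a special chart $w$ which is affine in these coordinates, with $\p w/\p\z=\p/\p y_1$ and $y_1=\z$. Then
\begin{equation}\label{pos}
\Ric(V,\bar V)>0.
\end{equation}
We may also assume that $\p_1,\dots,\p_l$ induce a frame of $E/I$, where $l:=n-m$, and that $r$ of the coordinate fields induce a frame of $Q$.

By Lemma \ref{alg}, on each leaf $y_a$ satisfies a non-trivial polynomial relation with $y_1,\dots,y_d$. We restrict this relation successively to $y_i=c_i$, for $2\le i\le d$, each time first dividing by the largest possible power of $y_i-c_i$. It follows that $y_a(b,\cdot)$ is an algebraic function of $\z$ for every $b$.

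The set of $b$ for which such a relation of a given degree exists is analytic. By Baire's theorem, one of these sets is all of $D^{n-1}$. Cramer's rule then gives a non-zero polynomial $P_a(b;\z,y)$ in $(\z,y)$, with coefficients holomorphic in $b$, such that $P_a(b;\z,y_a)=0$. We take it of minimal degree in $y$, so that $\p_yP_a(b;\z,y_a)\not\equiv0$, and fix $b_0$ such that none of these functions vanishes identically on the line $b=b_0$. From now on we identify this line with $D$.

By implicit differentiation, all partial derivatives of $y_a$, restricted to $D$, are polynomials in $\z$, $y_a$ and $1/\p_yP_a$. They are thus meromorphic functions on a compact connected Riemann surface $\Gamma\supset D$, with poles in a fixed finite set $\Sigma$. We include in $\Sigma$ the zeros of $\d\z$, so that $\z$ is a local coordinate everywhere on $\Gamma':=\Gamma\setminus\Sigma$.

\smallskip
\emph{Step 2: continuation of the coefficients.} Let $\cA$ be the algebra generated by the regular functions on the affine curve $\Gamma'$ and their conjugates. Its elements are the restrictions to the diagonal of the regular functions on the surface $\Gamma'\times\overline{\Gamma'}$, where the bar denotes the conjugate curve. Since the diagonal is maximally totally real, the restriction is injective. We need two elementary facts.

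(a) If a quotient of elements of $\cA$ is holomorphic on an open set, then it is meromorphic on $\Gamma$. Indeed, it does not depend on the second variable.

(b) Let $0\ne f\in\cA$. At all but finitely many zeros of $f$, some derivative $\p_{\bar\z}^jf$ is not zero, and $|\p_\z\p_{\bar\z}\log f|$ tends to infinity as we approach the point within $\{f\ne0\}$. To see this, consider the reduced zero curve of $f$ in the surface. Each horizontal or vertical component meets the diagonal in one point. The curve has finitely many singular points, and the remaining components have finitely many points with horizontal or vertical tangent. Near any other point, $f=f_1\psi^j$ with $f_1\ne0$, $j\ge1$ and $\psi_\z\psi_{\bar\z}\ne0$. Then $\p_{\bar\z}^jf\neq0$ on $\{\psi=0\}$, and
\[\p_\z\p_{\bar\z}\log f=-j\,\psi_\z\psi_{\bar\z}\,\psi^{-2}+O(|\psi|^{-1}).\]

By Lemma \ref{line}(i), the restrictions to $D$ of $g_{i\bar j}$, $\mu_{a\bar j}$ and of all their derivatives extend to elements of $\cA$. Consider the matrices, in the coordinate frames, of the projection $E\to Q$, of the vectors $e_a$, and of $C$. They are holomorphic on $D$. They are also rational expressions in the preceding functions, because $L=\ker\rho$ and because $T$ is a constant linear combination of the $e_a$ on $D$. By (a), they are meromorphic on $\Gamma$.

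We enlarge $\Sigma$ so that on $\Gamma'$ these matrices have no poles, each $C^j$ has rank $r_j$, and $\p_1,\dots,\p_l,e_1,\dots,e_m$ remain a basis. A non-zero coefficient of $\Theta$ on $D$ has the form $f/(\det g)^{2r}$ with $f\in\cA$. We also add to $\Sigma$ the exceptional points in (b), for $f$ and for $\det g$. Finally, we replace $D$ by a smaller disc disjoint from $\Sigma$.

Let $\Gamma^+\subset\Gamma'$ be the open set where the continued matrix $(g_{i\bar j})$ is positive definite. At each point of $\Gamma^+$ the continued derivatives form the infinite jet of a K\"ahler metric. The coordinate expressions of
\begin{equation}\label{inv}
\Phi_j,\qquad\nu,\qquad\Ric(V,\bar V)=-\p_\z\p_{\bar\z}\log\det g
\end{equation}
thus define real analytic functions on $\Gamma^+$. By the choice of $\Sigma$,
\begin{equation}\label{good}
\text{at each point of }\Gamma^+,\quad \nu>0\ \text{ and }\ \Phi_j>0\ \text{ for some }j.
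\end{equation}

\smallskip
\emph{Step 3: completeness implies $\Gamma^+=\Gamma'$.} Let $\sigma:[0,1]\to\Gamma'$ be a smooth path starting in $D$, and let $c:=w(b_0,\cdot)$. Consider the set of $s$ such that $\sigma([0,s])\subset\Gamma^+$ and $c$ continues analytically along $\sigma|_{[0,s]}$ as a map into $Z_0$. This set is open and contains $0$. Assuming that it contains $[0,s_0)$, we show that it contains $s_0$.

The continuation of $c$ is tangent to $\cN$, and the $e_a$ continue as a parallel frame of $c^*I$. By the identity theorem, the derivative of $\pi\circ c$ is still $V=\sum\dot y_ae_a$. It does not vanish, since $\dot y_1=1$. We can therefore apply Lemma \ref{line}(i) in a special chart around each point of the continued curve. It shows that the geometric quantities $\Phi_j$, $\nu$ and $\Ric(V,\bar V)$ are real analytic along $c$. Hence they agree with the functions \eqref{inv} along $\sigma|_{[0,s_0)}$.

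The speed of the path $\pi\circ c\circ\sigma$ is bounded on $[0,s_0)$. As $M$ is complete, the path converges to a point $p\in M$, and the parallel fields $T$ and $e_a$ converge as well. In particular $\Ric(V,\bar V)$ stays bounded. By (b), $\det g$ does not vanish at $\sigma(s_0)$, so $\sigma(s_0)\in\Gamma^+$. Now \eqref{good} shows first that $p\in U^*$, so that $c(\sigma(s))$ has a limit in $Z$, and then that this limit belongs to $Z_0$.

In a small foliation chart around the limit, the tail of $c\circ\sigma$ lies in a single local leaf $N$, which contains the limit. We normalize the frame and the functions of Lemma \ref{alg} on $N$ so that they agree with the $e_a$ and $y_a$ along the tail. They embed $N$ as a closed submanifold of a neighbourhood of $y(\sigma(s_0))$ in $\CC^m$. The holomorphic map $y:\Gamma'\to\CC^m$ sends a non-empty open subset of a small disc around $\sigma(s_0)$ into this submanifold, hence it sends the whole disc into it. Composing with the inverse of the embedding continues $c$ across $\sigma(s_0)$. As $\Gamma'$ is connected, we conclude that $\Gamma^+=\Gamma'$.

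\smallskip
\emph{Step 4: the contradiction.} Consider on $D$ the Gram matrix $(\la\p_i^\perp,\p_j^\perp\ra)_{i,j\le l}$. By \eqref{two} it is of the form $h(\z,\z)$, for a unique matrix $h(\z,\z')$ of regular functions on $\Gamma'\times\overline{\Gamma'}$. By analytic continuation, at every $\z\in\Gamma'$ the matrix $h(\z,\z)$ is the Gram matrix of $\p_1,\dots,\p_l$ modulo the span of the $e_a$, for the positive definite form $(g_{i\bar j}(\z))$. So $h(\z,\z)$ is positive definite on all of $\Gamma'$.

Fix $\z_0\in D$, and let $X,X'$ belong to the span of $\p_1,\dots,\p_l$. By analytic continuation, the right hand side of \eqref{two} equals $h(\z,\z)(X,X)$ for all $\z\in\Gamma'$. Polarizing in both $X$ and $\z$ gives
\[h(\z,\z_0)(X,X')=\Big\la X^\perp(\z_0)+\sum_as_aW_a(\z_0),\ X'^\perp(\z_0)\Big\ra.\]
If $h(\z,\z_0)$ were singular, the first entry of this product would vanish for some $X\ne0$. Then \eqref{two} and \eqref{bk} would give
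\[h(\z,\z)(X,X)=-R_{\z_0}(X,\bar X,e,\bar e)\le0,\]
which is impossible. Thus the meromorphic function $\det h(\cdot,\z_0)$ on $\Gamma$ has all its zeros and poles in $\Sigma$.

We conclude as in Rosenlicht's theorem on units \cite{R}. Up to constant factors there are only countably many such functions. For fixed $\z\in D$, the continuous function $\z_0\mapsto\p_\z\log\det h(\z,\z_0)$ therefore takes countably many values, so it is constant. It follows that $\log\det h(\z,\z)$ is harmonic on $D$. But $\det G$ is constant on $D$, and $\det G\cdot\det h$ is the Gram determinant of the holomorphic frame $\p_1,\dots,\p_l,e_1,\dots,e_m$. Hence $\Ric(V,\bar V)=0$, contradicting \eqref{pos}.
\end{proof}

\section{Proof of Theorem \ref{main}}

The Ricci rank is additive for products. By the de Rham theorem, it suffices to prove that $r=n$ when $M$ is simply connected, irreducible and not flat. The compact case is known \cite{HSW}, \cite{Y}, so we take $M$ non-compact. We have $r>0$ by \eqref{null}, and we suppose that $r<n$. Let $S:=g^{i\bar j}\Ric_{i\bar j}$ be the scalar curvature. The letter $K$ will denote various positive constants.

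By Proposition \ref{par} and \eqref{null}, $L$ has a parallel unit section $T$ on a small ball $B(p_0,2\delta)\subset U$. For this section, the differential of the map $\Psi_z$ in \eqref{psi} is a parallel transport. Hence $\Psi_z$ is a local isometry, and it maps $B(p_0,\delta)$ onto $B(\Psi_z(p_0),\delta)$. The map $\gamma(z):=\Psi_z(p_0)$ parametrizes a complex line in a flat leaf, so it is holomorphic and Lipschitz on $\CC$, and
\begin{equation}\label{tube}
\gamma^*\rho=0,\qquad S\le K\ \text{ on the $\delta$-neighbourhood of }\gamma(\CC).
\end{equation}

Ni and Tam proved that on a simply connected complete K\"ahler manifold satisfying \eqref{bk} and without compact factor, the mean value of $S$ on $B(o,s)$ is at most $K/s$, for a fixed point $o$ and all $s>0$ \cite[Theorem 0.4]{NT1}. By volume comparison, its mean value on $B(p,s)$ is at most $Ks^{-1}(1+d(o,p)/s)^{2n}$. The heat kernel of $\Delta:=g^{i\bar j}\p_i\p_{\bar j}$ satisfies the Li--Yau bound \cite{LY}
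\[H(p,q,t)\le K\,\mathrm{vol}(B(p,\sqrt t))^{-1}e^{-2c\,d(p,q)^2/t}\]
for some $c>0$. Summing over annuli of width $\sqrt t$ around $p$, we obtain for all $s\ge0$ and $t>0$
\begin{equation}\label{heat}
\int_{d(p,q)\ge s}H(p,q,t)S(q)\,\d q\le K\,e^{-cs^2/t}\,t^{-1/2}\Big(1+\frac{d(o,p)}{\sqrt t}\Big)^{2n}.
\end{equation}
We can thus define
\[u(p,t):=\int_MH(p,q,t)S(q)\,\d q,\qquad f(p,t):=\int_0^tu(p,t')\,\d t'.\]
Since $M$ is not flat, $u>0$ for $t>0$. We apply \eqref{tube} and \eqref{heat} with $s=\delta$ for small times, and \eqref{heat} with $s=0$ for large times. For some $a>0$ this gives
\begin{align}
f(\gamma(z),t)&\le K+Ke^{-a/t}(1+|z|)^{2n}&&\text{for }t\le1,\ z\in\CC,\label{small}\\
f(\gamma(z),t)&\le K\sqrt t&&\text{for }t\ge1,\ |z|=1.\label{large}
\end{align}

We use three known facts about the Hodge heat equation for $(1,1)$-forms, on complete non-compact K\"ahler manifolds satisfying \eqref{bk}. Time is normalized so that on functions the equation reads $\p_t=\Delta$.

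First, let $\rho$ be a closed semi-positive $(1,1)$-form such that the mean value of $|\rho|$ on $B(o,s)$ is $o(s^2)$. Then there is a solution $\eta_t$, $t\ge0$, with $\eta_0=\rho$, which is closed and semi-positive (Ni and Tam \cite[Theorem 4.1 and the proof of Theorem 5.1]{NT2}). This applies to the Ricci form. The trace of $\eta_t$ equals $u$, by the uniqueness of nonnegative solutions of the heat equation \cite{LY}. Since $\eta_t$ is closed, the K\"ahler identities give $\p_t\eta_t=i\p\bar\p u$, that is,
\begin{equation}\label{eta}
\eta_t=\rho+i\p\bar\p f(\cdot,t).
\end{equation}
By \eqref{heat}, $\eta_t$ has polynomial growth, uniformly on compact subintervals of $(0,\infty)$.

Second, a semi-positive solution with this growth satisfies Ni's differential Harnack inequality \cite[Theorem 1.1]{N}. For closed $\eta_t=i\eta_{i\bar j}\,\d z^i\wedge\d\bar z^j$ it reads
\begin{equation}\label{lyh}
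\p_tu+\frac ut+2\,\mathrm{Re}(Xu)+\eta_{i\bar j}X^i\bar X^j\ge0,\qquad\forall X\in E.
\end{equation}

Third, Hamilton's strong maximum principle holds for such a solution (\cite[Lemma 8.2]{H}, in the form of \cite[\S2]{NT1}): given $t_0>0$, the kernel of $\eta_t$ is a parallel subbundle of $E$ for all $t>t_0$ close to $t_0$. We take $t_0=\frac12$. Since $M$ is irreducible and $u>0$, there is $t_1<1$ such that
\begin{equation}\label{strict}
\eta_{t_1}>0\quad\text{on }M.
\end{equation}

Now consider the function $\tilde f(z,w):=f(\gamma(z),e^{w+\bar w})$ on $\CC^2$, and write $t=e^{w+\bar w}$. By \eqref{tube} and \eqref{eta},
\[\tilde f_{z\bar z}=\eta_{i\bar j}\,\gamma'^i\overline{\gamma'^j},\qquad
\tilde f_{z\bar w}=t\,\p_z(u\circ\gamma),\qquad
\tilde f_{w\bar w}=t^2\Big(\p_tu+\frac ut\Big).\]
So \eqref{lyh} implies that $\tilde f$ is plurisubharmonic. Consequently the mean value $\chi(s,\tau)$ of $f(\gamma(z),e^\tau)$ over the circle $|z|=e^s$ is a convex function of $(s,\tau)\in\mathbb{R}^2$. It is non-decreasing in each variable.

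As in Lelong's theory of growth in separate variables \cite{LG}, convexity lets us trade one variable for the other. For large $s$, define $\tau$ by $ae^\tau=4ns$. Then \eqref{small} and \eqref{large} give
\[2\chi(s,0)\le\chi(2s,-\tau)+\chi(0,\tau)\le K+Ke^{-4ns}(1+e^{2s})^{2n}+K\sqrt s=O(\sqrt s).\]
Since $t_1<1$, we also have $\chi(s,\log t_1)=O(\sqrt s)$. A convex non-decreasing function of sublinear growth is constant. The subharmonic function $f(\gamma(\cdot),t_1)$ thus has constant circle means, so it is harmonic. By \eqref{tube} and \eqref{eta}, this means that $\gamma^*\eta_{t_1}=0$, contradicting \eqref{strict}. Hence $r=n$, and Theorem \ref{main} is proved.

\section{Final remark}

Proposition \ref{par} needs both the sign of the curvature and the completeness of $M$, and not merely the completeness of the leaves of $L$. Let $P:=z_1z_3+z_2z_3^2$ on $\CC^3$, and consider the K\"ahler potentials $|z|^2\pm|P|^2$. Wherever they define a metric, its bisectional curvature is
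\[R(X,\bar X,Y,\bar Y)=\mp\frac{|P_{ij}X^iY^j|^2}{1\pm|\d P|^2},\qquad |\d P|^2=\sum_i|P_i|^2.\]
In both cases the Ricci rank is $2$, and $L$ is spanned by $\p_2-2z_3\p_1$. It is not parallel.

With the upper sign we get the complete metric induced on the graph of $P$, a developable hypersurface of the kind studied in \cite{WZ3}. So Theorem \ref{main} fails for nonpositive bisectional curvature, although its analogue holds for compact manifolds \cite{WZ1}, \cite{L}.

With the lower sign we get a metric satisfying \eqref{bk} on $\{|\d P|<1\}$. All the leaves of $L$ are complete, since $\d P$ is constant along them. The leaves of $\cN$ project into the planes $z_3=\mathrm{const}$, and along these planes the curvature blows up at finite distance. This is the behaviour which completeness rules out in Step 3 of Section 4.

\begin{thebibliography}{WZ3}

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

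\bibitem[B]{B} D. Burns, \emph{Curvatures of Monge--Amp\`ere foliations and parabolic manifolds}, Ann. of Math. \textbf{115} (1982), 349--373.

\bibitem[C]{C} H.-D. Cao, \emph{On dimension reduction in the K\"ahler--Ricci flow}, Comm. Anal. Geom. \textbf{12} (2004), 305--320.

\bibitem[H]{H} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem[HSW]{HSW} A. Howard, B. Smyth, H. Wu, \emph{On compact K\"ahler manifolds of nonnegative bisectional curvature, I}, Acta Math. \textbf{147} (1981), 51--56; part II by H. Wu, ibid., 57--70.

\bibitem[LG]{LG} P. Lelong, L. Gruman, \emph{Entire functions of several complex variables}, Springer, 1986.

\bibitem[LY]{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.

\bibitem[L]{L} G. Liu, \emph{Compact K\"ahler manifolds with nonpositive bisectional curvature}, Geom. Funct. Anal. \textbf{24} (2014), 1591--1607.

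\bibitem[Ma]{Ma} R. Maltz, \emph{The nullity spaces of curvature-like tensors}, J. Differential Geom. \textbf{7} (1972), 519--523.

\bibitem[MM]{MM} A. Moroianu, S. Moroianu, \emph{On pluricanonical locally conformally K\"ahler manifolds}, Int. Math. Res. Not. (2017).

\bibitem[N]{N} L. Ni, \emph{A monotonicity formula on complete K\"ahler manifolds with nonnegative bisectional curvature}, J. Amer. Math. Soc. \textbf{17} (2004), 909--946. Numbering as in arXiv:math/0307275.

\bibitem[NT1]{NT1} L. Ni, L.-F. Tam, \emph{Plurisubharmonic functions and the structure of complete K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. \textbf{64} (2003), 457--524. Numbering as in arXiv:math/0304096.

\bibitem[NT2]{NT2} L. Ni, L.-F. Tam, \emph{Poincar\'e--Lelong equation via the Hodge Laplace heat equation}, Compos. Math. \textbf{149} (2013), 1856--1870. Numbering as in arXiv:1109.6102.

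\bibitem[O]{O} OpenAI, \emph{Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint (2026), github.com/openai/math.

\bibitem[R]{R} M. Rosenlicht, \emph{Some rationality questions on algebraic groups}, Ann. Mat. Pura Appl. \textbf{43} (1957), 25--50.

\bibitem[WZ1]{WZ1} H. Wu, F. Zheng, \emph{Compact K\"ahler manifolds with nonpositive bisectional curvature}, J. Differential Geom. \textbf{61} (2002), 263--287.

\bibitem[WZ2]{WZ2} H. Wu, F. Zheng, \emph{K\"ahler manifolds with slightly positive bisectional curvature}, in: Explorations in complex and Riemannian geometry, Contemp. Math. \textbf{332} (2003), 305--325.

\bibitem[WZ3]{WZ3} H. Wu, F. Zheng, \emph{On complete developable submanifolds in complex Euclidean spaces}, Comm. Anal. Geom. \textbf{10} (2002), 611--646.

\bibitem[Y]{Y} C. Yu, \emph{A note on Wu--Zheng's splitting conjecture}, arXiv:1109.2504.

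\end{thebibliography}

\end{document}
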